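# Sasakian-Einstein 5-Manifolds with Arbitrary Second Betti Number

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M_2$ be the simply connected spin 5-manifold with $H_2=(\mathbb Z/2)^2$. We prove that $\#l(S^2\times S^3)\,\#\,nM_2$ carries a Sasakian-Einstein metric for all $l,n\ge0$, and infinitely many families of them when $l\geq 1$. This proves a conjecture of Park and Won and removes its restriction $l\le 8$. Conversely, every simply connected Sasakian-Einstein 5-manifold with sufficiently large second Betti number has this form. The existence problem for simply connected 5-manifolds is thereby decided in all but finitely many cases. We also find simply connected spin 5-manifolds that have positive Sasakian structures but no Sasakian-Einstein metric.

## 0. Introduction

A Sasakian-Einstein manifold is the link of a Ricci-flat Kähler cone. In dimension five these links are a major source of positive Einstein metrics, and they occur as horizons of D3-branes in the AdS/CFT correspondence [KW]. The simply connected ones are spin. By Smale [Sm], each is therefore determined by $H_2$, and is a connected sum of copies of $S^2\times S^3$ and of the manifolds $M_m$ with $H_2(M_m,\mathbb Z)=(\mathbb Z/m)^2$. The basic problem is to decide which of these sums occur. We write
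$$M(l,n)=S^5\,\#\,l(S^2\times S^3)\,\#\,nM_2 .$$

Boyer, Galicki and Nakamaye [BGN] constructed non-regular Sasakian-Einstein structures on $M(l,0)$ for $l=1,\dots,7$. Their largest families have complex dimensions $0,1,2,3,4,5,5$, and they asked what happens for $l\ge9$. Kollár [Kol2] found infinitely many families of dimension $l-1$ on $M(l,0)$ for every $l\ge 6$. Toric metrics exist for every $l$ [CFO], and Collins and Székelyhidi [CS] found infinitely many further examples among Brieskorn links. For well-formed hypersurfaces, the setting of [BGN], K-stability has now been completely determined [JKW]. All of these manifolds have torsion-free homology. In the presence of torsion the main general results are the following.

**Theorem** [Kol1, PW]:

1. *The torsion of $H_2$ of a closed simply connected Sasakian-Einstein 5-manifold is one of $(\mathbb Z/m)^2$ with $m\geq1$, $(\mathbb Z/2)^{2n}$, $(\mathbb Z/3)^4$, $(\mathbb Z/3)^6$, $(\mathbb Z/3)^8$, $(\mathbb Z/4)^4$, $(\mathbb Z/5)^4$.*
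2. *For $m\ge12$, the manifold $M(l,0)\#M_m$ is Sasakian-Einstein if and only if $1\le l\le8$, or $l=0$ and $30\nmid m$.*
3. *$M(0,n)$ is Sasakian-Einstein for every $n$.*

This leaves two infinite directions open: many copies of $M_2$, and small torsion with large $b_2$. In the first direction, Park and Won conjectured that $M(l,n)$ is Sasakian-Einstein for $l\le8$ and $n\ge2$. As recorded in [JKPW, §1], this was known for $l=0,1$, and that paper proves it for $l=2$. Finitely many cases with $l\geq3$ are also known; see [BN]. In the second direction, no example with torsion and $b_2>9$ seems to have been known (compare [Gom]), nor any bound on $b_2$ for torsion $(\mathbb Z/m)^2$ with $m<12$. We treat both directions.

**Theorem A**: *For all $l,n\ge0$ the manifold $M(l,n)$ admits a Sasakian-Einstein metric. If $l\ge1$, it admits infinitely many families of quasi-regular, non-regular Sasakian-Einstein structures, each of complex dimension*

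1. *$2n+2$, if $n\ge1$;*
2. *$\max(l,2)$, if $n=0$.*

*Each isometry class of metrics occurs at most finitely often in a family, and different families share none.*

**Theorem B**: *There is a constant $l_0$ with the following property. A closed simply connected 5-manifold with $b_2\ge l_0$ admits a Sasakian-Einstein metric if and only if it is diffeomorphic to some $M(l,n)$, that is, if and only if it is spin and the torsion of $H_2$ is killed by $2$. One may take $l_0=10^{11}$.*

Together with the theorem quoted above, these results leave only finitely many simply connected 5-manifolds undecided. Each of them has $b_2<l_0$ and one of fourteen torsion groups. Kollár's restrictions hold for all positive Sasakian structures. The restriction in Theorem B does not:

**Theorem C**: *For every $l\geq1$ the manifold $M(l,0)\#M_3$ admits a positive Sasakian structure. For $l\ge l_0$ it admits no Sasakian-Einstein metric.*

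In Theorem A the case $l=0$ is quoted from [PW]. The case $n=0$, $l\ge2$ is a modest extension of [CS], included so that Theorem A supersedes each item of the main theorem of [BGN]. The main new case is $n\geq1$, $l\ge2$. It combines branch curves of large multiplicity, an idea from [Kol2], with a hyperelliptic branch curve of multiplicity two, as in [PW, JKPW]. We perturb a log Calabi-Yau pair whose reduced boundary is a long chain of rational curves. One weighted blow-up then kills the orbifold fundamental group without affecting the log canonical estimate.

For Theorem B we run a minimal model program and follow the different along a divisor of small log discrepancy. This method goes back to Shokurov [Sho] and Keel and McKernan [KMc].

Our value of $l_0$ is very crude, and we do not settle the finitely many remaining manifolds. Part 2 of the quoted theorem shows that $l_0\geq 9$.

**Question**: *Does Theorem B hold with $l_0=9$?*

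## 1. Seifert Bundles over Log del Pezzo Orbifolds

We write a complex 2-orbifold as a pair $(Z,\Delta)$ with $\Delta=\sum(1-\frac1{m_i})D_i$, and call such coefficients *standard*. The orbifold is *Fano* if $L=-(K_Z+\Delta)$ is ample. Then $Z$ is rational, and $b_2(Z)$ equals the Picard number $\rho(Z)$. The group $\pi_1^{orb}(Z,\Delta)$ is the fundamental group of the complement of $\operatorname{Sing}Z\cup\operatorname{Supp}\Delta$, modulo the $m_i$-th powers of the meridians of the $D_i$.

Call the orbifold *admissible* if the determinant is injective on each local uniformizing group. This holds at a smooth point of $Z$ if $\Delta$ has simple normal crossings there and the multiplicities $m_i$ of its branches are coprime.

**Theorem 1.1** [BG1, Kol1]:

1. *If $(Z,\Delta)$ is the quotient of a quasi-regular Sasakian structure on a closed simply connected 5-manifold $M$, then*
$$H_2(M,\mathbb Z)=\mathbb Z^{b_2(Z)-1}\oplus\bigoplus_i(\mathbb Z/m_i)^{2g(D_i)}.\tag{1.2}$$
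*If the structure is Sasakian-Einstein, then $(Z,\Delta)$ is a Kähler-Einstein Fano orbifold.*
2. *Let $(Z,\Delta)$ be an admissible Fano orbifold with $\pi_1^{orb}=1$. The circle bundle of an indivisible root of its orbifold canonical bundle is a smooth simply connected spin 5-manifold with a positive Sasakian structure. It is Sasakian-Einstein if $(Z,\Delta)$ is Kähler-Einstein.*
3. *The link of an isolated weighted homogeneous hypersurface singularity is Sasakian-Einstein if its quotient is a Kähler-Einstein Fano orbifold.*

To compute fundamental groups we use a special case of a theorem of Nori [No, Proposition 3.27].

**Theorem 1.3**: *Let $X$ be a smooth projective surface, $C\subset X$ a smooth irreducible curve with $C^2>0$, and $D$ a reduced curve meeting $C$ transversally. If $X\setminus D$ is simply connected, then $\pi_1(X\setminus(C\cup D))$ is abelian. It is therefore generated by a meridian of $C$.*

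## 2. The Existence of Kähler-Einstein Metrics

We use the terminology of [KM]. Let $(Z,\Delta)$ be a log del Pezzo pair, that is, a klt surface pair with $L=-(K_Z+\Delta)$ ample. For a prime divisor $v$ over $Z$, let $A_\Delta(v)$ be its log discrepancy and put
$$T_L(v)=\sup\{t:\operatorname{vol}(L-tv)>0\},\qquad S_L(v)=\frac1{L^2}\int_0^\infty \operatorname{vol}(L-tv)\,dt,\qquad \delta=\inf_v \frac{A_\Delta(v)}{S_L(v)} .$$

**Theorem 2.1**:

1. [DK] *A Fano orbifold is Kähler-Einstein if, for some $\gamma>\frac23$, the pair $(Z,\Delta+\gamma G)$ is klt for every effective $\mathbb Q$-divisor $G\equiv L$.*
2. [Ber, LTW, LXZ] *A Fano orbifold is Kähler-Einstein if and only if it is K-polystable.*
3. [FO, BJ] *A log del Pezzo pair is K-semistable if and only if $\delta\ge1$, and it is K-polystable if $\delta>1$. Moreover $T_L\le 3S_L$. Hence K-semistability implies $T_L(v)\le 3A_\Delta(v)$ for all $v$.*
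4. [LZ] *K-semistability and K-polystability ascend and descend along crepant finite Galois morphisms of log Fano pairs.*

Since $(Z,\Delta)$ is klt, the hypothesis of part 1 holds as soon as $(Z,\Delta+\frac34G)$ is log canonical (lc) for all such $G$.

We use two standard tests at a smooth point $x$ of a surface, for an effective $\mathbb Q$-divisor $G$. First, $G$ is lc at $x$ if $\operatorname{mult}_xG\le1$. Second, let $D\not\subset\operatorname{Supp}G$ be a curve smooth at $x$. If $c\le1$ and $(G\cdot D)_x\le1$, then $cD+G$ is lc at $x$ by inversion of adjunction.

Fix $n\geq1$ and put $e=n-1$. On the Hirzebruch surface $\mathbb F_e$, let $E$ be a section with $E^2=-e$ and let $F$ be a fibre. The divisor $H=E+(e+1)F$ is very ample. Choose a smooth curve $C\in|2H|$ that meets $E+F$ transversally and misses $E\cap F$. Then $C\cdot E=C\cdot F=2$. Since $K+C\sim eF$, the genus of $C$ is $n$. Moreover
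$$K+E+F+\tfrac12C\equiv0.\tag{2.2}$$

**Lemma 2.3**: *Let $a,b\ge0$ be rational with $a+b\le\frac12$, and let $G\equiv aE+bF$ be effective. Then $\big(\mathbb F_e,\ (1-a)E+(1-b)F+\frac12C+G\big)$ is lc.*

**Proof**: Write $G=uE+wF+G'$, where $G'$ contains neither $E$ nor $F$. An effective class has nonnegative coordinates in the basis $E,F$, so $u\le a$ and $w\le b$. Replacing $(a,b,G)$ by $(a-u,b-w,G')$ does not change the pair. So we may assume that $G$ contains neither curve. We have
$$G\cdot E=b-ea\le b,\qquad G\cdot F=a,\qquad G\cdot H=a+b.$$

The local intersection number of $(1-b)F+\frac12C+G$ with $E$ is at most $(1-b)+b=1$ at $E\cap F$, and at most $\frac12+b$ at other points. At a point of $F\setminus E$, the local intersection number of $\frac12C+G$ with $F$ is at most $\frac12+a$. Outside $E\cup F$, the multiplicity of $\frac12C+G$ is at most $\frac12+G\cdot H\le1$. The two tests complete the proof. ∎

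## 3. Three Series of Kähler-Einstein Orbifolds

A curve and its strict transforms are denoted by the same letter.

### Series I: $l\ge2$, $n\ge1$

Keep the notation of Lemma 2.3. Let $\tau:X\to\mathbb F_e$ be a sequence of $l-2$ blow-ups, each centred at a node of the total transform of $E+F$. The reduced total transform is a chain
$$D=D_0+\dots+D_{l-1},\qquad D_0=E,\quad D_{l-1}=F.$$
We have $X\setminus D\cong\mathbb A^2$, and (2.2) gives $K_X+D+\frac12C\equiv0$.

There is an ample $\mathbb Q$-divisor $\sum\alpha_iD_i$ with all $\alpha_i>0$. To find one, start from $H$, and at each blow-up subtract a small multiple of the exceptional curve from the pull-back. The divisor $\tau^*F$ is nef, has degree one on $D_0$, and does not contain $D_0$. After adding a large multiple of it, we may assume that $(\sum\alpha_iD_i)\cdot D_0>\alpha_0$.

These conditions on $(\alpha_i)$ define a nonempty open cone. By the prime number theorem, there are infinitely many tuples of distinct primes $m_0,\dots,m_{l-1}\ge5$ such that
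$$B=\sum_i\frac1{m_i}D_i\ \text{ is ample}\qquad\text{and}\qquad B\cdot D_0>\frac1{m_0}.\tag{3.1}$$
Fix such a tuple and put $k=(m_0+1)/2$.

Choose one of the two points $o\in C\cap D_0$, and local coordinates at $o$ with $D_0=\{t=0\}$ and $C=\{y=0\}$. Let $\sigma:Z\to X$ be the weighted blow-up in which $t$ has weight $k$ and $y$ has weight $1$. Its exceptional curve $\Gamma$ satisfies
$$K_Z=\sigma^*K_X+k\Gamma,\quad \sigma^*D_0=D_0+k\Gamma,\quad \sigma^*C=C+\Gamma,\quad \Gamma^2=-\tfrac1k,\quad \Gamma\cdot D_0=1.$$
On $Z$ put
$$\Delta=\tfrac12C+\sum_i\Big(1-\frac1{m_i}\Big)D_i .$$
Thus $\Gamma$ is not a branch curve, and $\rho(Z)=l+1$.

**Proposition 3.2**: *$(Z,\Delta)$ is an admissible Kähler-Einstein Fano orbifold.*

**Proof**: Since $\frac{k}{m_0}-\frac12=\frac1{2m_0}$, the formulas above give
$$L\equiv\sigma^*B-\frac1{2m_0}\Gamma=\sum_i\frac1{m_i}D_i+\frac12\Gamma.\tag{3.3}$$
Hence
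$$L\cdot\Gamma=\frac1{2m_0k}>0,\qquad L\cdot D_0=B\cdot D_0-\frac1{2m_0}>0,\qquad L\cdot D_i=B\cdot D_i>0\quad(i\ge1).$$
Every other curve meets $D\cup\Gamma$, because the complement of $D\cup\Gamma$ is affine. So $L$ is ample by Nakai's criterion.

The only singular point of $Z$ is the origin of the chart $t=u^k$, $y=uv$. This chart is $\mathbb C^2/\mu_k$, with action $(u,v)\mapsto(\zeta u,\zeta^{-1}v)$. The only branch curve through the point is $C=\{v=0\}$. Putting $v=s^2$ gives an orbifold chart with group $\mu_{2k}$, acting by $(u,s)\mapsto(\xi^2u,\xi^{-1}s)$. The determinant is $\xi$, which is injective. At all other points $\Delta$ has simple normal crossings with coprime multiplicities. So the orbifold is admissible.

Let $G\equiv L$ be effective, and let $G_0$ be its push-forward to $\mathbb F_e$. Since $K_Z+\Delta+G\equiv0$, this divisor is the pull-back of its push-forward
$$K_{\mathbb F_e}+\Big(1-\frac1{m_0}\Big)E+\Big(1-\frac1{m_{l-1}}\Big)F+\frac12C+G_0 .$$
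Here $G_0\equiv \frac1{m_0}E+\frac1{m_{l-1}}F$ and $\frac1{m_0}+\frac1{m_{l-1}}<\frac12$. By Lemma 2.3 the pair on $\mathbb F_e$ is lc. Hence $(Z,\Delta+G)$ is lc, and Theorem 2.1(1) applies. ∎

### Series II: $l=1$, $n\ge0$

Take $Z=\mathbb F_{n-2}$ for $n\ge2$, $Z=\mathbb F_1$ for $n=1$, and $Z=\mathbb F_0$ for $n=0$. Let $F$ be the fibre class and $E$ a section with $E^2=2-n$, so that $K_Z\sim-2E-nF$.

The class $2E+(2n-1)F$ is very ample. Let $C$ be a smooth member transversal to $E$. Then $C\cdot E=3$ and $K_Z+C\sim(n-1)F$, so $C$ has genus $n$. For an odd integer $m>\max(12,2n)$ put
$$\Delta=\tfrac12C+(1-a)E,\qquad a=\tfrac1m.$$

**Proposition 3.4**: *$(Z,\Delta)$ is an admissible Kähler-Einstein Fano orbifold.*

**Proof**: Admissibility is clear, and $L\equiv aE+\frac12F$ is ample because $m>2n$. Let $G\equiv L$ be effective. Then $G\cdot F=a$ and $G\cdot C=1+3a\le\frac43$. We check that $\Delta+\frac34G$ is lc.

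Write $G=uE+G'$ with $E\not\subset \operatorname{Supp}G'$. Then $u\le a$, and $G'\cdot E=(a-u)(2-n)+\frac12\le2a+\frac12$. So the local intersection numbers of $\frac12C+\frac34G'$ with $E$ are at most $\frac78+\frac32a\le1$. This handles the points of $E$.

Next write $G=wC+G''$ with $C\not\subset\operatorname{Supp}G''$. Then $2w\le a$, and $\frac34G''\cdot C\le\frac34G\cdot C\le1$. This handles $C\setminus E$. At any other point, $\frac34\operatorname{mult}G\le\frac34G\cdot C\le1$, because $C$ is very ample. Theorem 2.1(1) applies. ∎

### Series III: $l\ge2$, $n=0$

Let $p,q$ be coprime with $1<p<q<2p$, and let $t_0,\dots,t_l$ be distinct nonzero complex numbers. Consider the isolated weighted homogeneous singularity
$$V:\quad u^2-v^2=\prod_{i=0}^l(z^p-t_iw^q).\tag{3.5}$$
When the $t_i$ are the $(l+1)$-st roots of unity, the next result is due to Collins and Székelyhidi [CS]. Our proof passes to a quotient pair as in [LST], and then interpolates as in [LS].

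**Proposition 3.6**: *The link of $V$ is Sasakian-Einstein.*

**Proof**: Put $d=l+1$ and $(x_0,x_1,y)=(z^p,w^q,u^2)$. This defines a crepant Galois morphism from the quotient orbifold of $V$ to the pair
$$P=\mathbb P(1,1,d),\qquad \Delta=\big(1-\tfrac1p\big)F_0+\big(1-\tfrac1q\big)F_1+\tfrac12(C_0+C_1).$$
Here $F_j=\{x_j=0\}$, $C_0=\{y=0\}$ and $C_1=\{y=\prod(x_0-t_ix_1)\}$. Let $h=\mathcal O_P(1)$ and $\kappa=\frac13(\frac1p+\frac1q)$. Then $L\equiv3\kappa h$, and $\kappa<\frac1q<\frac1p$.

Each pair $(P,(1-\frac1d)C_j)$ is a crepant quotient of $\mathbb P^2$ by $\mu_d$. So it is K-semistable, with polarization $3h$. Averaging over $j$ gives
$$A_{\Delta'}\ge S_{3h},\qquad\text{where }\Delta'=\tfrac12\big(1-\tfrac1d\big)(C_0+C_1).$$

Define $\Delta''$ by $\Delta=\kappa\Delta'+(1-\kappa)\Delta''$. Its coefficients are
$$\frac{1-1/p}{1-\kappa},\qquad\frac{1-1/q}{1-\kappa},\qquad\frac12+\frac{\kappa}{2d(1-\kappa)},$$
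and they all lie in $(0,1)$. Its support is toric near the vertex and has simple normal crossings elsewhere. Hence $(P,\Delta'')$ is klt, and $A_{\Delta''}\ge cA_\Delta$ for some $c>0$. Therefore
$$A_\Delta=\kappa A_{\Delta'}+(1-\kappa)A_{\Delta''}\ge S_L+(1-\kappa)c\,A_\Delta .$$
So $\delta(P,\Delta)>1$, and Theorems 2.1 and 1.1(3) apply. ∎

## 4. The Topology of the 5-Manifolds

**Proposition 4.1**: *The orbifolds of Series I and II have trivial orbifold fundamental group. The Sasakian-Einstein manifolds of all three series are diffeomorphic to $M(l,n)$.*

**Proof**: In Series I, the open set
$$U=Z\setminus(C\cup D\cup\Gamma)=\mathbb F_e\setminus(C\cup E\cup F)$$
has fundamental group surjecting onto $\pi_1^{orb}$. By Theorem 1.3, $\pi_1(U)$ is generated by a meridian $\gamma$ of $C$.

Let $f$ be a rational function on $\mathbb F_e$ with divisor $C-2E-2(e+1)F$. The map $f:U\to\mathbb C^*$ sends $\gamma$ to a generator, so it is an isomorphism on $\pi_1$. Near $o$, the function $f$ is a unit times $y/t^2$. Hence $\operatorname{ord}_\Gamma f=1-2k$, and a meridian of $\Gamma$ equals $\gamma^{1-2k}$. In $\pi_1^{orb}$ we thus have $\gamma^{1-2k}=\gamma^2=1$, so $\gamma=1$.

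In Series II, $Z\setminus E$ is an $\mathbb A^1$-bundle over $\mathbb P^1$. So $\pi_1(Z\setminus(C\cup E))$ is again generated by $\gamma$. Let $\gamma_E$ be a meridian of $E$. Intersecting $C$ and $E$ with the classes $F$ and $E$ gives the relations
$$\gamma_E\gamma^2=1,\qquad \gamma_E^{2-n}\gamma^3=1 .$$
Hence $\gamma^{2n-1}=1$. Since $\gamma^2=1$ in $\pi_1^{orb}$, this group is trivial.

In both series $\rho(Z)=l+1$, the curve $C$ has multiplicity $2$ and genus $n$, and all other branch curves are rational. Theorem 1.1 gives a simply connected spin Sasakian-Einstein manifold with $H_2=\mathbb Z^l\oplus(\mathbb Z/2)^{2n}$. By Smale's theorem it is $M(l,n)$.

In Series III the parameter space is connected and the weights are fixed. So the link is diffeomorphic to the Brieskorn link with exponents $(2,2,(l+1)p,(l+1)q)$. This link is $M(l,0)$; see [CS]. ∎

## 5. The Moduli Problem

On a compact 5-manifold other than the round sphere, a Sasakian metric determines its Sasakian structure up to conjugation. This is due to Tanno and to Tachibana and Yu; see [BGN, Proposition 7.14]. An isomorphism of Sasakian structures induces isomorphisms of the quotient orbifolds and of the complex cones. So it suffices to count these.

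**Series I.** Different sets of primes $\{m_i\}$ give different orbifolds, so fix the $m_i$ and $\tau$. An isomorphism between two members respects $C$ and each $D_i$, because their multiplicities are distinct. It also respects $\Gamma$, whose numerical class is determined by (3.3) and has negative square. It therefore descends to an element of the group $\mathcal G$ of automorphisms of $\mathbb F_e$ preserving $E$ and $F$. We have $\dim\mathcal G=e+4$ and $\dim|2H|=3e+8$.

The stabilizer of $C$ in $\mathcal G$ is finite. Indeed, its identity component fixes the three points $E\cap(C\cup F)$, so it fixes $E$ pointwise and preserves every fibre. It then fixes the three points where a general fibre meets $C\cup E$, so it is trivial.

Thus the space of pairs $(C,o)$ contains a smooth subvariety of dimension
$$(3e+8)-(e+4)=2n+2$$
that meets each orbit in a finite set. This is the required family.

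**Series II.** Different values of $m$ give different orbifolds. The stabilizer of $(C,E)$ in $\operatorname{Aut}Z$ is finite by the same argument, using the three points of $C\cap E$. The number of moduli is $\dim|C|+\dim|E|-\dim\operatorname{Aut}Z$, which is $2n+2$ in every case:

| $n$ | $\dim\lvert C\rvert$ | $\dim\lvert E\rvert$ | $\dim\operatorname{Aut}Z$ |
|---|---|---|---|
| $0$ | $5$ | $3$ | $6$ |
| $1$ | $8$ | $2$ | $6$ |
| $2$ | $11$ | $1$ | $6$ |
| $\ge3$ | $3n+5$ | $0$ | $n+3$ |

**Series III.** The singularity (3.5) has the same Tjurina algebra as the plane curve germ $\prod(z^p-t_iw^q)=0$. By the Mather-Yau theorem [MY], it determines this germ, and hence $(p,q)$.

On the minimal embedded resolution of the germ, the branches meet the last exceptional curve at the points $t_i$, in a coordinate for which the adjacent exceptional curves lie at $0$ and $\infty$. So $V$ determines $\{t_i\}$ up to scaling and inversion. Setting $t_0=1$ gives a family of dimension $l$ in which each isomorphism class occurs finitely often. There are infinitely many choices of $(p,q)$.

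All the quotient orbifolds have nontrivial isotropy, so none of these structures is regular. Propositions 3.2, 3.4, 3.6 and 4.1, together with these counts, prove Theorem A for $l\ge1$. The case $l=0$ is part 3 of the theorem quoted in the introduction. ∎

## 6. Proof of Theorems B and C

We recall Shokurov's adjunction formula; see [Pro, Chapter 2]. Let $Y$ be a klt surface and $R$ a prime divisor. Let $\Xi=\sum c_j\Xi_j$ be effective and not contain $R$, and suppose that $(Y,\Xi+R)$ is lc. On the normalization $R^\nu$,
$$(K_Y+\Xi+R)|_{R^\nu}=K_{R^\nu}+\sum_x\delta_x\,x .$$
If $(Y,R)$ is not plt at $x$, then $\delta_x=1$ and $\Xi$ misses $x$. Otherwise $Y$ has a cyclic quotient singularity of some order $k\ge1$ at $x$, and
$$\delta_x=1-\frac{1-\sum k_jc_j}{k},\qquad k_j=k\,(\Xi_j\cdot R)_x\in\mathbb Z_{\ge0},\qquad \sum k_jc_j\le1.\tag{6.1}$$

When the $c_j$ are standard, (6.1) has the following consequences.

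- We have $\delta_x=1-1/r_x$ with $r_x\in\{1,2,\dots,\infty\}$. We call the $r_x$ the *orders* along $R$.
- If $r_x$ is finite, then $r_xR$ is Cartier at $x$.
- If a component $C$ of $\Xi$ with coefficient $1-\frac1m$, $m\ge3$, passes through $x$, then $r_x=km$ and $(C\cdot R)_x=m/r_x$.

The next lemma is well known. We include its proof.

**Lemma 6.2**: *If $\Xi$ has standard coefficients and $(Y,\Xi+cR)$ is klt for some $c>\frac56$, then $(Y,\Xi+R)$ is lc.*

**Proof**: Otherwise the log canonical threshold $t$ of $R$ lies in $(\frac56,1)$. Extract a divisor $E$ of log discrepancy zero for $(Y,\Xi+tR)$. It is a rational curve lying over a point of $R$, so it meets the strict transform of $R$. The coefficients $\delta_x$ along $E$ add up to $2$.

By (6.1), a point of $E\cap R$ contributes $1-(1-t)/k\in(\frac56,1)$. So there are one or two such points. The remaining contributions are standard or equal to $1$. They must add up to a number in $(1,\frac76)$ in the first case, and in $(0,\frac13)$ in the second. No sum of elements of $\{\frac12,\frac23,\frac34,\dots\}\cup\{1\}$ lies in either interval. ∎

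We also need the bound of Alexeev and Mori [AM], in the form stated in [Wi, Proposition 6.1]. *If all log discrepancies of a log del Pezzo pair $(Z,\Delta)$ exceed $\epsilon$, where $0<\epsilon<1/\sqrt3$, then the minimal resolution of $Z$ has Picard number at most $128/\epsilon^5$.*

**Proposition 6.3**: *Let $(Z,\Delta)$ be a K-semistable Fano orbifold. Suppose that $\Delta$ has a component $C$ of positive geometric genus and multiplicity $m\ge3$. Then $\rho(Z)\le128\cdot60^5$. If some prime divisor $R\ne C$ over $Z$ has $A_\Delta(R)\le\frac1{60}$, then $\rho(Z)\le20$.*

**Proof**: Curves of negative self-intersection on $Z$ are rational, so $C$ is nef. Suppose that there is no such $R$. Lowering the coefficient of $C$ to $\frac23$ gives a log del Pezzo pair whose log discrepancies all exceed $\frac1{60}$. The bound of Alexeev and Mori then applies.

From now on let $R\neq C$ satisfy $a:=A_\Delta(R)\le\frac1{60}$.

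*Step 1: a minimal model program.* Let $Y_0=Z$ if $R$ lies on $Z$, and otherwise let $Y_0\to Z$ be the extraction of $R$. The pull-back of $L$ is
$$L_0=-\big(K_{Y_0}+\Xi+(1-a)R\big),$$
where $\Xi$ has standard coefficients and contains $C$.

We construct surfaces $Y_i$ on which $(Y_i,\Xi+(1-a)R)$ is klt and the push-forward $L_i$ of $L_0$ is nef and big. On such a surface the cone of curves is polyhedral, and every extremal ray can be contracted. Put
$$\lambda_i=\max\{\lambda: L_i-\lambda R\text{ is nef}\}\geq 0.$$
If $\rho(Y_i)>1$, contract an extremal ray on which $L_i-\lambda_iR$ vanishes and $R$ is positive.

This contraction is not a fibration over a curve. If it were, a general fibre $\Phi\cong\mathbb P^1$ would satisfy $R\cdot\Phi\ge1$. It would also satisfy $C\cdot\Phi\ge2$, because $C$ is not rational. Then
$$0\le L_i\cdot\Phi\le2-\tfrac43-(1-a)<0,$$
which is absurd.

So the contraction is a birational morphism $f_i:Y_i\to Y_{i+1}$. It contracts a rational curve $\Gamma_i$ with $R\cdot\Gamma_i>0$, and hence $\Gamma_i\ne R,C$. Since $L_i$ is nef, the new pair is klt, and $L_{i+1}$ is nef and big. Also
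$$L_i-\lambda_iR=f_i^*(L_{i+1}-\lambda_iR),$$
so $\lambda_{i+1}\ge\lambda_i$.

The process ends with a surface $Y_s$ of Picard number one, on which $L_s\equiv TR$ with $T=\lambda_s>0$. For each $i<s$ we have $(L_i-TR)\cdot\Gamma_i\le0$. So $L_i-TR$ is the pull-back of $L_{i+1}-TR$ plus a nonnegative multiple of $\Gamma_i$. Thus $L_0-TR$ is numerically equivalent to an effective divisor, and Theorem 2.1(3) gives
$$0<T\le3a.\tag{6.4}$$
By Lemma 6.2, every pair $(Y_i,\Xi+R)$ is lc.

*Step 2: the last surface.* We work on $Y_s$, where $R$ is ample. Put
$$\theta=-(K+\Xi+R)\cdot R=2-2g(R^\nu)-\sum_x\Big(1-\frac1{r_x}\Big),\qquad \beta=\frac{C\cdot R}{m}=\sum_{x\in C\cap R}\frac1{r_x}>0 .$$
Since $K+\Xi+R\equiv(a-T)R$, we have
$$\theta=(T-a)R^2.\tag{6.5}$$

Take a resolution on which $C$ is smooth. It is a rational surface, so $h^0(K+C)=g(C)\ge1$ there. Pushing forward gives $(K+C)\cdot R\ge0$ on $Y_s$. As $\Xi+\frac1mC\ge C$, it follows that
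$$0<R^2\le\beta-\theta.\tag{6.6}$$
For $x\in C$ we have $r_x\ge3$, so $\frac1{r_x}\le\frac12(1-\frac1{r_x})$. Hence $\beta\le\frac12(2-\theta)$, and
$$R^2\le1-\tfrac32\theta.\tag{6.7}$$

Suppose that $\theta<0$. The Euler characteristic of a hyperbolic orbifold curve is at most $-\frac1{42}$, so $|\theta|\ge\frac1{42}$. But (6.5) and (6.7) give $|\theta|<a(1+\frac32|\theta|)$. Hence $|\theta|<\frac2{117}<\frac1{42}$, a contradiction.

So $\theta\ge0$, and $R^\nu=\mathbb P^1$. Consider the orders that exceed $1$.

- If there are at most two of them, then $\theta\ge\beta$. This contradicts (6.6).
- If they are $(2,2,r)$ with $2\le r\le\infty$, then $\theta=1/r$. Since $C$ can only pass through the third point, again $\theta\ge\beta$.
- They cannot be $(2,2,2,2)$, because $C$ meets $R$ at a point of order at least $3$.
- If they are $(2,3,3)$, $(2,3,4)$ or $(2,3,5)$, then $\theta\ge\frac1{30}$. But (6.4), (6.5) and (6.7) give $\theta\le2aR^2<2a\le\frac1{30}$.

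Therefore the orders are $(2,3,6)$, $(2,4,4)$ or $(3,3,3)$. In each case $\theta=0$, so $T=a$ and $R^2\le1$.

*Step 3: counting the contractions.* We now know that $\lambda_i\le a$ for all $i$. Since $(K_{Y_i}+\Xi+R)\cdot\Gamma_i=(a-\lambda_i)R\cdot\Gamma_i$, we have
$$K_{Y_i}+\Xi+R=f_i^*(K_{Y_{i+1}}+\Xi+R)-c_i\Gamma_i,\qquad c_i=\frac{(a-\lambda_i)\,R\cdot\Gamma_i}{-\Gamma_i^2}\ge0 .$$
Restrict this equality to $R^\nu$, which is the same curve for all $i$. No order $r_x$ decreases under $f_i$. If $\lambda_i<a$, then at least one order increases, because $\Gamma_i$ meets $R$. On $Y_s$ we have $\sum(r_x-1)\le8$. So there are at most $8$ contractions with $\lambda_i<a$.

The remaining contractions have $\lambda_i=a$, and they come last. For such $i$, the divisor $L_i-aR$ is the pull-back of $L_s-aR\equiv0$. Hence $R^2=L_i^2/a^2>0$ on $Y_i$. The orders on $Y_i$ agree with those on $Y_s$, so $12R$ is Cartier and $12R^2$ is a positive integer. Each contraction strictly increases $R^2$, and the final value is at most $1$. So there are at most $11$ such contractions.

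Thus $\rho(Z)\le\rho(Y_0)=s+1\le20$. ∎

**Proof of Theorem B**: The manifolds $M(l,n)$ are Sasakian-Einstein by Theorem A. Conversely, let $M$ be a closed simply connected Sasakian-Einstein 5-manifold. It is spin. If the torsion of $H_2$ is killed by $2$, then $M$ is some $M(l,n)$ by Smale's theorem. So suppose that $H_2$ has an element of finite order at least $3$. We must show that $b_2(M)<10^{11}$.

We first show that the structure is quasi-regular. Otherwise the closure of the Reeb flow is a torus of dimension at least two. A nearby rational vector in its Lie algebra is the Reeb field of a quasi-regular positive Sasakian structure [BG2]. The quotient of that structure is a Fano orbifold $(Z,\Delta)$ with a nontrivial $\mathbb C^*$-action. By (1.2), $\Delta$ has a component $C$ of positive genus, and $\mathbb C^*$ must fix $C$ pointwise. On an equivariant resolution, a curve of fixed points is the source or the sink of the action. So $Z$ is birational to $C\times\mathbb P^1$. This is impossible, since $Z$ is rational.

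Hence $M$ has a Kähler-Einstein Fano quotient $(Z,\Delta)$, which is K-semistable by Theorem 2.1(2). By (1.2), some branch curve has positive genus and multiplicity at least $3$. Proposition 6.3 now gives
$$b_2(M)=\rho(Z)-1<128\cdot60^5<10^{11}.\qquad∎$$

**Proof of Theorem C**: On $\mathbb P(1,1,2)$ take the ruling $F=\{x_0=0\}$. Take also a smooth curve $C$ of degree $4$ that misses the vertex and is transversal to $F$. It has genus one. Let $Z$ be the blow-up of $l$ distinct points of $F$, none of which is the vertex or lies on $C$. Denote the exceptional curves by $E_1,\dots,E_l$. For a power of two $m>6l$, put
$$\Delta=\tfrac23C+\big(1-\tfrac1m\big)F .$$
Then
$$L\equiv\Big(\frac13+\frac1m\Big)F+\frac13\sum_jE_j,\qquad L\cdot E_j=\frac1m,\qquad L\cdot F=\frac16+\frac1{2m}-\frac lm>0 .$$
The complement of $F\cup\bigcup E_j$ is $\mathbb A^2$, so $L$ is ample.

At the vertex put $x_0=s^m$. The local group is $\mu_{2m}$, acting by $(s,x_1)\mapsto(\xi s,\xi^mx_1)$. Its determinant $\xi^{m+1}$ is injective, because $m+1$ is odd and $2m$ is a power of two. At the points of $C\cap F$ the multiplicities $3$ and $m$ are coprime. So $(Z,\Delta)$ is admissible.

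Theorem 1.3, applied on the resolution $\mathbb F_2$ of $\mathbb P(1,1,2)$, shows that $\pi_1^{orb}$ is generated by a meridian $\gamma$ of $C$. A function on $\mathbb P(1,1,2)$ with divisor $C-4F$ has order $-4$ along $E_1$. As in Proposition 4.1, this gives $\gamma^4=\gamma^3=1$, so $\pi_1^{orb}=1$.

Theorem 1.1 now yields a simply connected spin positive Sasakian manifold with $H_2=\mathbb Z^l\oplus(\mathbb Z/3)^2$. This manifold is $M(l,0)\#M_3$. The last assertion follows from Theorem B. ∎
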